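# Identity Testing for Arithmetic Formulas of Bounded Read

Claude

*Autonomous unpublished manuscript*

## Abstract

We study deterministic polynomial identity testing (PIT) for read-$k$ arithmetic formulas, in which every variable labels at most $k$ leaves.

For every constant $k$ and over every field, we give a white-box test that runs in polynomial time. We also construct a hitting set of size $n^{O(\log n)}$ for these formulas and their affine orbits. To our knowledge, polynomial or quasi-polynomial tests were previously known only for $k\le 4$, or under an extra assumption such as multilinearity or constant depth. Both results follow from a bound on multiplicities: at a point where no input of a product gate vanishes, a nonzero read-$k$ formula vanishes to an order bounded in terms of $k$ alone.

## 1 Introduction

Polynomial identity testing asks whether a given arithmetic computation produces the zero polynomial. Evaluating at a random point solves the problem, and removing the randomness is a central goal of algebraic complexity. An efficient deterministic test for general circuits would imply lower bounds that are currently out of reach [KI04], so much of the work concerns restricted models. See the survey [SY10].

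One basic restriction limits how often a formula may read each variable. A read-once formula cannot hide a cancellation, since the two inputs of a gate share no variable. With more reads, distant parts of the formula can cancel, and the depth may be linear in the number of variables. Anderson, van Melkebeek and Volkovich [AMV15] handled any constant number of reads when every gate computes a multilinear polynomial. The general case remained open.

In this paper we resolve the white-box version of this problem. In the black-box setting we obtain quasi-polynomial time, as is known for multilinear formulas. We do not obtain hitting sets of polynomial size for formulas of unbounded depth.

### 1.1 Basic definitions and notation

We write $[n]=\{1,\dots,n\}$, assume $n\ge2$, and take logarithms to base 2.

**Definition 1.1.** A *formula* over a field $\mathbb F$ is a rooted binary tree whose leaves are labelled by variables $x_1,\dots,x_n$ or by elements of $\mathbb F$, and whose other nodes are sum or product gates. Its *size* is its number of nodes. It is *read-$k$* if each variable labels at most $k$ leaves.

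A read-$k$ formula has degree at most $k$ in each variable, and hence total degree at most $kn$. We often identify a node with the polynomial that it computes.

A *point* is an element of $K^n$ for some extension field $K$ of $\mathbb F$. A point $a$ *hits* a polynomial $f$ if $f=0$ or $f(a)\ne0$. A *hitting set* for a class of polynomials contains, for each member, a point that hits it. A *white-box* test is given the formula, whereas a *black-box* test may only evaluate it. As usual, if $\mathbb F$ is too small we work in an extension of polynomial size.

**Definition 1.2.** The *multiplicity* $\operatorname{mult}_a f$ of a nonzero polynomial $f$ at a point $a$ is the least total degree of a monomial of $f(a+x)$.

**Definition 1.3.** A point is *regular* for a formula if it hits both children of every product gate.

### 1.2 Previous results

Shpilka and Volkovich [SV15] tested sums of $k$ read-once formulas in time $n^{O(k)}$ in the white-box setting and $n^{O(k+\log n)}$ in the black-box setting. Minahan and Volkovich [MV18] improved the latter bound to $n^{O(k)}$. The result closest to ours is the following.

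**Theorem 1.4 ([AMV15]).** Multilinear read-$k$ formulas of size $s$ have a deterministic white-box test running in time $s^{O(1)}n^{k^{O(k)}}$, and a black-box test running in time $n^{k^{O(k)}+O(k\log n)}$.

Without multilinearity, Agrawal, Saha, Saptharishi and Saxena [ASSS16] gave polynomial-size hitting sets when the depth is also constant and the characteristic is zero or large. Their model further allows powering gates and sparse polynomials at the leaves. For unbounded depth, Mahajan, Rao and Sreenivasaiah [MRS14] gave polynomial-time white-box tests for $k=2$ and $k=3$. Kaplan and Shpilka [KS26] recently treated $k=4$.

For $k\ge5$, the best bound that we know of comes from viewing the formula as a read-$k$ oblivious branching program. The test of Anderson, Forbes, Saptharishi, Shpilka and Volk [AFSSV18] then takes time $2^{\tilde O(n^{1-1/2^{k-1}})}$, given the order of the reads.

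Quasi-polynomial hitting sets for affine orbits of read-once formulas were constructed in [MS21, ST21].

### 1.3 Our results

Our first result is a polynomial-time test for every constant $k$. Throughout, $c(k)$ denotes a sufficiently large function of $k$ alone.

**Theorem 1.5.** Over any field, a deterministic algorithm decides with $s^{O(1)}n^{c(k)}$ field operations whether a given read-$k$ formula of size $s$ computes zero. If it does not, the algorithm outputs a point where the formula is nonzero. Over $\mathbb Q$ and over finite fields, the bit complexity is polynomial for every fixed $k$.

In particular, one can decide in polynomial time whether two read-$k$ formulas are equivalent, as their difference is read-$2k$. Next, we give a black-box test.

**Theorem 1.6.** Over any field $\mathbb F$, there is an explicit hitting set of size
$$(kn)^{O(k^2\log n)}\cdot n^{c(k)}$$
for the polynomials $f(Ax+b)$, where $f$ is computed by a read-$k$ formula, $A\in \mathrm{GL}_n(\mathbb F)$ and $b\in\mathbb F^n$.

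For constant depth the size becomes polynomial, in every characteristic (Proposition 4.2). All of these results rest on the following theorem.

**Theorem 1.7.** There is a function $\mu(k)\le 2^{2^{2^{O(k)}}}$ with the following property. Over any field, if a read-$k$ formula computes $f\neq0$ and $a$ is a regular point for it, then $\operatorname{mult}_a f\le\mu(k)$.

Regularity cannot be dropped: the read-once formula $x_1\cdots x_n$ has multiplicity $n$ at the origin. The function $c(k)$ is also triply exponential, so for multilinear formulas Theorem 1.4 still has the better dependence on $k$.

### 1.4 Proof idea

Our argument resembles the method by which Con, Shpilka and Tamo [CST21] bound common subsequences of Reed–Solomon codewords. There, a long common subsequence gives increasing vectors of indices, together with a matrix that is forced to be singular. The order of the indices singles out a term of the determinant that arises from exactly one permutation, so the determinant is not zero. To obtain explicit points, they substitute $(\gamma-i)^\ell$ for the $i$th variable and apply the abc theorem for polynomials.

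In our setting, the $k$ reads of the variables take the place of the two codewords. If the multiplicity at a regular point is large, then some restriction of $f$ is divisible by a long product of variables. Among these variables we find a subsequence along which all $k$ reads are monotone. With respect to this subsequence, $f$ is a linear function of a product of matrices whose order depends only on $k$. This bounds the rank of a certain large matrix. On the other hand, exactly one permutation contributes to its determinant, which is a contradiction.

Theorem 1.7 says that the lowest homogeneous part of $f(a+x)$ has constant degree. In characteristic zero, the substitution of [CST21] keeps such a form nonzero. In positive characteristic we use a monomial curve instead. Moving along the curve takes us from a point that hits the children of all product gates to a point that also hits the output.

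Several other ingredients have earlier sources.

- Shifting to a good point and ruling out long monomials is the "hardness of representation" approach of [SV15].
- The fact behind Proposition 2.1, that branching programs with invertible layers have a monomial of small support, is due to Agrawal, Gurjar, Korwar and Saxena [AGKS15].
- Lemma 2.4 is a variant of the monotone subsequence argument of [AFSSV18].
- The induction in Section 4 follows the fragmentation technique of [AMV15].

The new step is the reduction of an arbitrary bounded-read formula, at a regular point, to a program of constant width with invertible layers.

### 1.5 Organization

We prove Theorem 1.7 in Section 2, Theorem 1.5 in Section 3, and Theorem 1.6 in Section 4. Section 5 lists open questions.

## 2 Bounded-read formulas vanish to bounded order

### 2.1 An algebraic condition

We begin with a condition that prevents a polynomial from being divisible by many variables.

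**Proposition 2.1.** For $i\in[m]$, let $M_i(x_i)$ be a $w\times w$ matrix over $K[x_i]$ such that $M_i(0)$ is invertible. Let $L$ be a $K$-linear functional on $w\times w$ matrices. If
$$f=L\big(M_1(x_1)\cdots M_m(x_m)\big)$$
is nonzero and divisible by $x_1\cdots x_m$, then $m<w^2$.

*Proof.* Put $C_i=M_i(0)$. For $0\le i,j\le m$ define
$$U_i=M_1\cdots M_i\,(C_1\cdots C_i)^{-1},\qquad V_j=C_1\cdots C_j\,M_{j+1}\cdots M_m .$$
Let $H$ be the matrix of order $m+1$ over $K(x_1,\dots,x_m)$ with entries $H_{ij}=L(U_iV_j)$. Row $i$ of $H$ is the image of $U_i$ under a fixed linear map, so $\operatorname{rank}H\le w^2$.

For $i\le j$ we have
$$U_iV_j=M_1\cdots M_i\,C_{i+1}\cdots C_j\,M_{j+1}\cdots M_m .$$
Thus $H_{ij}$ is obtained from $f$ by setting $x_{i+1},\dots,x_j$ to zero. It equals $f$ when $i=j$, and it vanishes when $i<j$. Only the identity permutation contributes to the determinant, and $\det H=f^{m+1}\ne0$. Hence $m+1\le w^2$. ∎

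### 2.2 Aligning the reads

A *trunk* of a rooted binary tree is a union of root-to-leaf paths. A *tooth* of a trunk is the full subtree rooted at a node that is outside the trunk and whose parent is in the trunk. Every leaf lies either on the trunk or in exactly one tooth. A root-to-leaf path *separates* a set of leaves if no two of them lie in the same tooth of that path.

**Lemma 2.2.** Let $k\ge0$ and $m\ge2$. Let $\lambda_1,\dots,\lambda_k$ be injective maps from a set $I$ to the leaves of a rooted binary tree, where $|I|\ge m^{k!\,m^k}$. Then there are a set $J\subseteq I$ of size $m$ and root-to-leaf paths $\pi_1,\dots,\pi_k$ such that $\pi_j$ separates $\lambda_j(J)$ for every $j$.

*Proof.* We use induction on $k$, the case $k=0$ being trivial. Let $\alpha=m^{(k-1)!\,m^{k-1}}$, so that $|I|\ge\alpha^{km}$.

Suppose first that, for some $j$, some root-to-leaf path has at least $\alpha$ teeth that meet $\lambda_j(I)$. Let $\pi_j$ be this path, and keep one index for each of these teeth. The induction hypothesis, applied to the kept indices and the other $k-1$ maps, completes the proof.

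Otherwise, for every $j$, every root-to-leaf path has at most $\alpha-1$ teeth that meet $\lambda_j(I)$. We construct sets $I=I_1\supset\dots\supset I_m$ with $|I_q|\ge\alpha^{k(m-q+1)}$, and indices $i_q\in I_q$.

Given $I_q$, choose any $i_q\in I_q$, and let $\pi_{j,q}$ be the path from the root to $\lambda_j(i_q)$. If $q<m$, classify each $i\in I_q\setminus\{i_q\}$ by the $k$-tuple whose $j$th entry is the tooth of $\pi_{j,q}$ containing $\lambda_j(i)$. Let $I_{q+1}$ be a largest class. Since $|I_q|\ge\alpha^k$,
$$|I_{q+1}|\ge\frac{|I_q|-1}{(\alpha-1)^k}\ge\frac{|I_q|}{\alpha^k}.$$

Set $J=\{i_1,\dots,i_m\}$ and $\pi_j=\pi_{j,m}$. Fix $j$ and $q<q'$, and let $v$ be the root of the tooth of $\pi_{j,q}$ that contains $\lambda_j(I_{q+1})$. The path $\pi_j$ passes through $v$, because $i_m\in I_{q+1}$. Therefore each tooth of $\pi_j$ is either contained in the subtree of $v$ or disjoint from it. This subtree contains $\lambda_j(i_{q'})$ but not $\lambda_j(i_q)$, so no tooth of $\pi_j$ contains both. ∎

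**Lemma 2.3.** Let $k,m\ge1$ and $m'=k^2m+k$. Suppose that at least $(m')^{k!\,(m')^k}$ variables occur in a read-$k$ formula. Then there are a set $J$ of $m$ occurring variables and a trunk with at most $k$ leaves such that:

1. no variable of $J$ labels a leaf of the trunk;
2. each tooth contains at most one variable of $J$, possibly several times.

*Proof.* For each occurring variable $x_i$, list all of its leaves as $\lambda_1(i),\dots,\lambda_k(i)$, with repetitions if there are fewer than $k$. Lemma 2.2 gives a set $J'$ of $m'$ variables and paths $\pi_1,\dots,\pi_k$. Let the trunk be the union of these paths.

Each tooth of the trunk lies inside a tooth of $\pi_j$, for every $j$. It therefore contains at most one leaf of each $\lambda_j(J')$, and so at most $k$ variables of $J'$.

Discard the at most $k$ variables that label leaves of the trunk. Each remaining variable lies in at most $k$ teeth, so it shares a tooth with at most $k(k-1)<k^2$ others. Among the at least $k^2m$ remaining variables, we can greedily choose $m$ of which no two share a tooth. ∎

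Call a word over the integers *monotone* if it is non-decreasing or non-increasing.

**Lemma 2.4.** Let $m\ge\max(k,2)$ and $\kappa=4^k$. Consider a word over a set of at least $\kappa^{\kappa m}$ integers, in which each letter appears at most $k$ times. Then there is a set $J$ of $m$ letters such that deleting all other letters leaves a concatenation of at most $k$ monotone words.

*Proof.* By appending letters, we may assume that each letter appears exactly $k$ times. Let $p_j(i)$ be the position of the $j$th occurrence of $i$. Colour each pair $i<i'$ by the pattern in which the occurrences of $i$ and $i'$ interleave. There are at most $\binom{2k}{k}\le\kappa$ colours, so Ramsey's theorem gives a monochromatic set $J$ of size $m$.

From now on, all letters are taken from $J$. Whether $p_j(i)<p_{j'}(i')$ holds depends only on $j$, $j'$ and the relative order of $i$ and $i'$. In particular, each function $p_j$ is monotone.

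Call an index $j<k$ *ascending* if $p_{j+1}(i)<p_j(i')$ whenever $i<i'$, and *descending* if this inequality holds whenever $i>i'$. If $j$ is neither, call it a *break*. At a break, all $j$th occurrences precede all $(j+1)$st occurrences. The breaks thus cut $[k]$ into at most $k$ intervals, and cut the word into corresponding consecutive blocks. We show that each block is monotone.

This is clear for an interval with one element, so consider an interval $[j_0,j_1]$ with $j_0<j_1$. If $j$ is ascending, then for $i<i'$,
$$p_j(i)<p_{j+1}(i)<p_j(i')<p_{j+1}(i'),$$
so both $p_j$ and $p_{j+1}$ are increasing. Similarly, both are decreasing if $j$ is descending. Hence $j_0,\dots,j_1-1$ are all of the same type, which by symmetry we take to be ascending.

Let $h=j_1-j_0<m$ and choose letters $i_0<\dots<i_h$. Then
$$p_{j_1}(i_0)<p_{j_1-1}(i_1)<\dots<p_{j_0}(i_h).$$
It follows that $p_{j_1}(i)<p_{j_0}(i')$ for all $i<i'$. The block is therefore non-decreasing. ∎

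### 2.3 Proof of the multiplicity bound

Define
$$m=4^{3k-2},\quad \kappa=4^k,\quad m_1=\kappa^{\kappa m},\quad m_2=k^2m_1+k,\quad N(k)=m_2^{\,k!\,m_2^k},$$
and set $\mu(k)=kN(k)$. This function is increasing and satisfies the bound in Theorem 1.7.

**Proposition 2.5.** Let $\Phi$ be a read-$k$ formula over a field $K$, in which every child of a product gate is nonzero at the origin. Suppose that $\Phi$ computes a nonzero polynomial $f$ that is divisible by every variable occurring in $\Phi$. Then fewer than $N(k)$ variables occur in $\Phi$.

*Proof.* Suppose that at least $N(k)$ variables occur. We will write $f$ in the form excluded by Proposition 2.1.

*Choosing the variables.* Lemma 2.3 gives a set $J_1$ of $m_1$ variables and a trunk with at most $k$ leaves. Call an internal node of the trunk a *fork* if both of its children are in the trunk, and a *link* otherwise. There are at most $k-1$ forks, and each link carries one tooth. The links form maximal chains, each lying directly above its own fork or trunk leaf. Hence there are at most $2k-1$ chains.

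List the links chain by chain, each chain from top to bottom. For each link whose tooth contains a variable of $J_1$, write down the index of that variable. Every letter appears at most $k$ times in the resulting word. Let $J\subseteq J_1$ be the set of size $m$ given by Lemma 2.4, and rename its variables $x_1,\dots,x_m$, preserving their order.

Cut the list at the ends of the chains and between the monotone words. This partitions the links into $r\le3k-2$ *runs*. Each run consists of consecutive links of one chain, and the variables of $J$ appear along it in monotone order.

Let $K'$ be the field obtained by adjoining to $K$ all variables outside $J$. Over $K'$, each trunk leaf is a constant, and each tooth computes a polynomial in at most one of $x_1,\dots,x_m$.

*The matrix of a run.* Represent the value $z$ of a trunk node by the column vector $(z,1)^{\mathsf T}$. A link whose tooth computes $h$ multiplies the vector of its child in the trunk by
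$$\begin{pmatrix}1&h\\0&1\end{pmatrix}\quad\text{or}\quad\begin{pmatrix}h&0\\0&1\end{pmatrix},$$
according to whether it is a sum or a product gate.

Both matrices are invertible over $K'$ when $x_1=\dots=x_m=0$. Indeed, in the second case $h$ becomes a polynomial in the variables outside $J$ whose constant term is nonzero.

Let $R_e$ be the product, from top to bottom, of the matrices in the $e$th run. Grouping consecutive factors, and inserting identity matrices for absent variables, we get
$$R_e=R_{e,1}(x_1)\cdots R_{e,m}(x_m)\quad\text{or}\quad R_e=R_{e,m}(x_m)\cdots R_{e,1}(x_1),$$
with every $R_{e,i}(0)$ invertible. In the first case put $S_e=R_e$ and $S_{e,i}=R_{e,i}$. In the second case put $S_e=R_e^{\mathsf T}$ and $S_{e,i}=R_{e,i}^{\mathsf T}$. In both cases,
$$S_e=S_{e,1}(x_1)\cdots S_{e,m}(x_m).$$

*Combining the runs.* A fork applies to the vectors of its children one of the bilinear maps
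$$\big((z,y),(z',y')\big)\mapsto(zy'+z'y,\;yy'),\qquad \big((z,y),(z',y')\big)\mapsto(zz',\;yy').$$
Replace the matrix of each run by an arbitrary $2\times2$ matrix, and evaluate the trunk from its leaves upwards using these maps. Since the trunk is a tree, the first coordinate at the root is linear in each of the $r$ matrices, with coefficients in $K'$. Hence there is a $K'$-linear functional $L$ such that
$$f=L(S_1\otimes\dots\otimes S_r)=L\big(M_1(x_1)\cdots M_m(x_m)\big),\qquad M_i=S_{1,i}\otimes\dots\otimes S_{r,i}.$$

The matrices $M_i$ have order $2^r$, and each $M_i(0)$ is invertible. The polynomial $f$ is nonzero and divisible by $x_1\cdots x_m$. Proposition 2.1 gives $m<4^r\le4^{3k-2}=m$, a contradiction. ∎

*Proof of Theorem 1.7.* Replace every product gate that has an identically zero child by the constant $0$. The remaining nodes compute the same polynomials as before, and every child of a product gate is now nonzero at $a$. Next, replace each leaf $x_i$ by $x_i+a_i$. This gives a read-$k$ formula for $f(a+x)$ in which every child of a product gate is nonzero at the origin.

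Choose a monomial of $f(a+x)$ whose set of variables $I$ is minimal under inclusion, and set all variables outside $I$ to zero. The values at the origin do not change. The resulting polynomial is nonzero, and by minimality each of its monomials involves every variable of $I$. Proposition 2.5 gives $|I|<N(k)$. The chosen monomial has degree at most $k|I|\le\mu(k)$. ∎

## 3 Deterministic test for any $k$

We now turn the multiplicity bound into an algorithm. We need a curve on which no nonzero form of small degree vanishes. In characteristic zero we rely on the following extension of the Mason–Stothers abc theorem.

**Theorem 3.1 ([BM86, Vol85]).** Let $m\ge2$, and let $Y_0=Y_1+\dots+Y_m$, where $Y_0,\dots,Y_m\in\mathbb C[t]$ have no common root and $Y_1,\dots,Y_m$ are linearly independent. If $Y_0\cdots Y_m$ has $\nu$ distinct roots, then
$$\max_j\deg Y_j\le\binom m2(\nu-1).$$

**Construction 3.2.** For $d\ge1$, define $\beta^{(d)}(t)=(\beta_1,\dots,\beta_n)\in\mathbb F[t]^n$ as follows.

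- If $\operatorname{char}\mathbb F=0$, let $\beta_i=(t-i)^\ell$, where $\ell=n^{2d+1}$.
- Otherwise, choose a prime $P$ with $\max(n,d)<P\le2\max(n,d)$, and let $\beta_i=t^{b_i}$, where
$$b_i=\sum_{j=1}^d(i^j\bmod P)\,(dP)^{j-1}.$$

In both cases $\deg\beta_i\le D_d:=(2dn)^{3d}$.

The first curve is that of [CST21]. The second uses the classical power-sum construction of Sidon-type sets, and it would also work in characteristic zero.

**Lemma 3.3.** If $h$ is a nonzero homogeneous polynomial of degree $e\le d$ over an extension $K$ of $\mathbb F$, then $h(\beta^{(d)}(t))\ne0$ in $K[t]$.

*Proof.* It suffices to show that the monomials of degree $e$ in $\beta_1,\dots,\beta_n$ are linearly independent over the prime field. There are at most $n^d$ of them.

In characteristic zero, no two of these monomials are proportional. A minimal dependence can therefore be written as $Y_0=Y_1+\dots+Y_m$, where $2\le m<n^d$ and $Y_1,\dots,Y_m$ are linearly independent. Divide by the greatest common divisor. Each term is still a scalar times a product of powers of the polynomials $(t-i)^\ell$, and some term is not constant. Theorem 3.1 gives $\ell\le\binom m2(n-1)<n^{2d+1}$, a contradiction.

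In positive characteristic, suppose that two multisets of $e$ indices have the same sum of the $b_i$. No carries occur in base $dP$, so their first $d$ power sums agree modulo $P$. As $e<P$, Newton's identities show that the multisets agree modulo $P$. They are then equal, because $n<P$. Distinct monomials thus map to distinct powers of $t$. ∎

**Definition 3.4.** A *$d$-step* from a point $a\in K^n$ is a point
$$a'=a+u\,A\beta^{(d)}(t)\in K(u,t)^n,$$
where $u,t$ are new variables and $A\in\mathrm{GL}_n(\mathbb F)$.

**Lemma 3.5.** Let $a'$ be a $d$-step from $a$. If $f\ne0$ and $\operatorname{mult}_af\le d$, then $f(a')\ne0$. In particular, $a'$ hits every polynomial that $a$ hits.

*Proof.* Since $A$ is invertible, the lowest nonzero homogeneous part $h$ of $f(a+Ax)$ has degree $e=\operatorname{mult}_af$. The coefficient of $u^e$ in $f(a')$ is $h(\beta^{(d)}(t))$, which is nonzero by Lemma 3.3. ∎

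*Proof of Theorem 1.5.* Let $f_1,\dots,f_s$ be the polynomials computed at the nodes, ordered so that children precede their parents. Put $d=\mu(k)$, and fix a set $E\subseteq\mathbb F$ of $sknD_d+1$ elements.

The algorithm starts from $a^{(0)}=0$. For $j=1,\dots,s$, it evaluates the formula at all points
$$a^{(j-1)}+u\,\beta^{(d)}(t),\qquad (u,t)\in E^2,$$
and lets $a^{(j)}$ be one that maximizes the number of nonzero values among $f_1,\dots,f_j$. It declares the formula to be zero if and only if $f_s(a^{(s)})=0$.

We claim that $a^{(j)}$ hits $f_1,\dots,f_j$. By induction, $a^{(j-1)}$ hits $f_1,\dots,f_{j-1}$, so it is regular for the subformulas rooted at each of the first $j$ nodes. By Theorem 1.7, every nonzero polynomial among $f_1,\dots,f_j$ has multiplicity at most $d$ at $a^{(j-1)}$. By Lemma 3.5, it remains nonzero after the substitution $x=a^{(j-1)}+u\beta^{(d)}(t)$.

The product of these nonzero bivariate polynomials has degree less than $|E|$ in each variable. Some pair in $E^2$ therefore makes all of them nonzero, and the same holds for every maximizing pair. This proves the claim, and with it the correctness of the algorithm.

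There are $s|E|^2$ evaluations, so the number of field operations is $s^{O(1)}n^{c(k)}$. Over $\mathbb Q$, take $E=\{0,\dots,sknD_d\}$. Each coordinate of $a^{(j)}$ is then a sum of at most $s$ integers of polynomial bit length. Evaluating a formula at such a point takes polynomial time. ∎

## 4 Explicit hitting sets of quasi-polynomial size

The algorithm above fixes $u$ and $t$ after inspecting the formula. A black-box test has to keep them as variables, so we need to take few steps.

Call a variable *full* in a read-$k$ formula if it labels exactly $k$ leaves. The next proposition shows that, after one expensive step, each further step doubles the number of full variables that we can handle.

**Proposition 4.1.** Let $k\ge1$, and suppose that $a$ hits every read-$(k-1)$ formula over $\mathbb F$. Let $a^{(0)}$ be a $\mu(2k)$-step from $a$, and let $a^{(j+1)}$ be a $k$-step from $a^{(j)}$ for each $j\ge0$. Then $a^{(j)}$ hits every read-$k$ formula over $\mathbb F$ that has fewer than $2^j$ full variables.

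*Proof.* A formula without full variables is read-$(k-1)$. It is hit by $a$, and hence by every $a^{(j)}$. This covers the case $j=0$.

Assume the claim for $j$, and let $\Phi$ compute $f\ne0$ with fewer than $2^{j+1}$ full variables. We may assume that $f$ depends on every variable occurring in $\Phi$, since the others can be replaced by $0$. We may also assume that $\Phi$ has a full variable.

For a node $v$, let $\varphi(v)$ be the number of variables that label $k$ leaves in the subtree of $v$. The values of $\varphi$ at the two children of $v$ sum to at most $\varphi(v)$. Starting at the root, repeatedly move to a child with the larger value of $\varphi$, as long as this value is positive. We stop at a node $g$ with $\varphi(g)\ge1$ whose children, if any, are read-$(k-1)$. Every sibling passed on the way has $\varphi<2^j$, so it is hit by $a^{(j)}$.

Let $x_i$ be a variable all of whose $k$ occurrences lie in the subtree of $g$. Then
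$$f=Qg+Q',$$
where $Q$ and $Q'$ do not involve $x_i$, and $Q$ is the product of the siblings passed at product gates. Since $f$ depends on $x_i$, we have $Q\ne0$, and $g$ depends on $x_i$. It follows that $Q(a^{(j)})\ne0$.

Write $\bar h$ for $h|_{x_i=0}$, and consider the nonzero polynomial $g-\bar g$. According to whether $g$ is a leaf, a sum $g_1+g_2$, or a product $g_1g_2$, this polynomial equals
$$x_i,\qquad g_1+g_2+(-\bar g_1)+(-\bar g_2),\qquad\text{or}\qquad g_1g_2+(-\bar g_1)\,\bar g_2 .$$
Each expression is a read-$2k$ formula in which all children of product gates are read-$(k-1)$. Thus $a$ is regular for it. By Theorem 1.7 and Lemma 3.5, the polynomial $g-\bar g$ is nonzero at $a^{(0)}$, and hence at $a^{(j)}$.

Consequently, $g$ is not constant on the line through $a^{(j)}$ parallel to the $i$th axis. On this line, $Q$ is a nonzero constant and $Q'$ is constant. So $f$ restricts to a nonzero polynomial of degree at most $k$, which gives $\operatorname{mult}_{a^{(j)}}f\le k$. Lemma 3.5 now shows that $f(a^{(j+1)})\ne0$. ∎

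*Proof of Theorem 1.6.* Let $d_1,\dots,d_r$ be the following sequence. For $k'=1,\dots,k$ in turn, write $\mu(2k')$ once, and then write $k'$ a total of $\lfloor\log n\rfloor+1$ times. Define
$$\mathcal G=\sum_{q=1}^r u_q\,\beta^{(d_q)}(t_q).$$

Fix $A$ and $b$. The point $A\mathcal G+b$ is reached from $b$ by a $d_1$-step, then a $d_2$-step, and so on. Every point hits the read-$0$ formulas, which are constants, and a formula has at most $n$ full variables. Applying Proposition 4.1 for $k'=1,\dots,k$, we find that $f(A\mathcal G+b)\ne0$ for every nonzero $f$ computed by a read-$k$ formula.

This polynomial has degree at most $knD_{d_q}$ in each of $u_q$ and $t_q$. Let both variables range over a set of $knD_{d_q}+1$ field elements. The image of the resulting grid under $\mathcal G$ is a hitting set. It does not depend on $f$, $A$ or $b$, and it can be listed in time polynomial in the size of the grid.

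The $k$ entries of the form $\mu(2k')$ contribute a factor $n^{c(k)}$ to this size. Each of the other $O(k\log n)$ entries contributes a factor $(kn)^{O(k)}$. ∎

### 4.1 Polynomial size for constant depth

The *product depth* of a formula is the largest number of maximal blocks of consecutive product gates on a root-to-leaf path.

**Proposition 4.2.** Over any field, read-$k$ formulas of product depth at most $\Delta$, together with their affine orbits, have an explicit hitting set of size $n^{(\Delta+1)c(k)}$.

*Proof.* We show that, from any starting point, $\Delta+1$ consecutive $\mu(k)$-steps lead to a point that hits these formulas. If $\Delta=0$, there are no product gates and the starting point is regular. If $\Delta\geq1$, every child of a product gate is a product of read-$k$ formulas of product depth at most $\Delta-1$. By induction, the point reached after $\Delta$ steps is regular. In both cases, Theorem 1.7 and Lemma 3.5 apply to the last step. We then pass to a grid as in the proof of Theorem 1.6. ∎

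## 5 Open questions

The main remaining question is whether read-$k$ formulas of unbounded depth have explicit hitting sets of polynomial size. As far as we know, this is open even for multilinear formulas. The logarithm in our exponent comes only from the halving argument in Proposition 4.1.

We also do not know how fast the optimal bound in Theorem 1.7 grows. In characteristic zero it is at least $k$. Indeed, Horner's rule in $x+1$ computes $x^k$ with $k$ reads, and the children of its product gates take the nonzero values $1$ and $\pm\binom{k-1}{j}$, $0\le j<k$, at the origin. A polynomial upper bound would make both tests quasi-polynomial for polylogarithmic $k$.

Finally, it would be interesting to allow powering gates and sparse polynomials at the leaves, as [ASSS16] do in constant depth.
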